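# On the Limits of Adaptive Item Pricing in Subadditive Prophet Inequalities

Claude

*Autonomous unpublished manuscript*

## Abstract

Online combinatorial auctions with subadditive buyers admit a constant-competitive prophet inequality. It has remained open whether any mechanism that posts item prices achieves a constant ratio. Static anonymous prices were recently ruled out, but that result leaves open a seller who posts new prices to every buyer.

We show that adaptivity does not suffice. There are instances with $n$ i.i.d. subadditive buyers on which every item pricing has competitive ratio $\Omega(\log\log\log n/\log\log\log\log n)$, even if the prices are randomized, personalized, and chosen with full knowledge of the past. We complement this with an $O(\log\log n)$-competitive item pricing, so any super-constant lower bound needs a growing number of buyers.

## 1 Introduction

In an online combinatorial auction, $m$ items are sold to $n$ buyers who arrive one at a time. Their valuations are drawn independently from known distributions. Each buyer must be served on arrival, and the resulting welfare is compared with that of a prophet who sees all valuations in advance.

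For XOS buyers, one fixed price per item gives the optimal ratio of $2$ [13]. For subadditive buyers, Dütting, Kesselheim and Lucier [10] obtained $O(\log\log m)$ with such prices and conjectured a constant. Correa and Cristi [7] then proved that a constant-competitive online allocation exists. It can be implemented by prices [3], but this implementation prices bundles rather than items. Whether item prices can achieve a constant is listed as open in [6, 17, 19].

A recent result, reported in [20, reference 3 therein], answers the question for static anonymous prices: they achieve $O(\log\log\log m)$, and they achieve no constant, even with two buyers. However, two buyers are easy once prices may differ between buyers. Giving everything to the buyer with the larger expected value is $2$-competitive. Adaptive item prices are also known to be powerful elsewhere, as they approach the prophet in multi-unit XOS markets [6]. The relative power of static and dynamic prices, and of item and bundle prices, was raised as a general question in [9]. Here it takes the following form: **can adaptive item prices achieve a constant ratio for subadditive buyers?**

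We prove that they cannot. Our construction has a parallel in Jiang's work on non-adaptive matroid prophet inequalities [16]. Its hard instances place many low-value arrivals, each carrying a tiny risk, in front of a rare valuable one. An algorithm either plays safe and forgoes value, or takes the risk so often that the valuable arrival is blocked. We show that an item-pricing seller faces this dilemma even when fully adaptive.

### 1.1 Our Results

Table 1 compares our bounds with earlier ones. The mechanism classes are defined in Section 2.2.

**Table 1.** Competitive ratios for subadditive buyers.

| Mechanism | Lower bound | Upper bound |
|---|---|---|
| static anonymous item prices | unbounded for $n=2$ (see [20]) | $O(\log\log\log m)$ (see [20]) |
| dynamic item prices | $9/4$ [8] $\to$ $\Omega\left(\frac{\log\log\log n}{\log\log\log\log n}\right)$ (Theorem 3.1) | as above, and $O(\log\log n)$ (Theorem 4.1) |
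| arbitrary online allocation | $9/4$ [8] | $O(1)$ [7, 19] |

**No constant ratio for item prices.** In our instance, each buyer is *large* with a tiny probability and *small* otherwise. The small buyers together have negligible value. The seller cannot predict when a large buyer comes, and so must keep a valuable set affordable in many rounds. In each such round a small buyer takes a sliver of what is on offer. These losses accumulate until, in most rounds, no affordable set is valuable. Since the buyers are i.i.d., neither a random arrival order nor one chosen by the seller helps.

Two further ideas are needed.

- If the small buyers were additive, the seller could post an independent sample of their highest values as prices. The symmetry argument of [12, 7] would then preserve a constant fraction of the value. We break this symmetry with small buyers whose purchases respond to the whole price vector. Their response follows a digraph without short cycles, which prevents a few runs of the market from depending on each other circularly.
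- An adaptive seller can hold items in reserve, rotate them, or hide earlier sales. We show that limited stock forces the rounds with substantial offers into long chains of dependence. Along these chains, the accumulation argument applies at every scale.

**An upper bound that does not depend on $m$.** Personalized prices fixed in advance achieve $O(\log\log n)$. The proof combines the repeated squaring of [10] with Feige's rounding theorem [11].

### 1.2 Related Work

**Subadditive prophet inequalities.** Efficient constant-competitive allocation rules appear in [17, 19]. Cristi and Zhang [8] show that no online rule has ratio $9/4$ or better. To our knowledge, no super-constant lower bound was known for dynamic item prices. We know the static impossibility result only through its description in [20], and we neither use it nor compare techniques with it.

**The cost of non-adaptivity.** The gap between fixed and adaptive rules is studied for matroids in [16] and for multi-unit markets in [6, 15]. With [16] we share the accumulation of many small risks against a rare valuable arrival, and its repetition across levels.

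**Tools.** The digraphs we use are due to Anbalagan et al. [2] and rest on a theorem of Haight [14]. Valuations defined by covering numbers are a standard source of hard examples; see [10]. Our small buyers reveal prices through threshold comparisons in the spirit of [4]. We approximate their reports by the energy increment argument familiar from strong regularity lemmas [1].

## 2 Preliminaries

### 2.1 Subadditive Prophet Inequalities

A valuation on a finite set $M$ of items is a monotone function $v:2^M\to\mathbb R_{\ge0}$ with $v(\varnothing)=0$. It is *subadditive* if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is *XOS* if it is a maximum of nonnegative additive functions. XOS valuations are subadditive. All distributions over valuations in this paper have finite support.

**Definition 2.1 (Competitive ratio).** Let $\mathrm{OPT}$ be the maximum welfare of an allocation in hindsight, and let $\mathrm{ALG}$ be the welfare of a mechanism. Its competitive ratio on an instance is $\mathbb E[\mathrm{OPT}]/\mathbb E[\mathrm{ALG}]$.

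### 2.2 Item Pricing

**Definition 2.2 (Dynamic item pricing).** Before buyer $s$ arrives, the seller posts $p_s\in[0,\infty]^M$, with price $\infty$ on all sold items. This vector may depend on $s$, on private randomness, and on the purchases and valuations of all earlier buyers. Buyer $s$ takes a set $S$ maximizing $v_s(S)-p_s(S)$, where $p_s(S)=\sum_{j\in S}p_{s,j}$.

The pricing is *non-adaptive* if each buyer's prices for unsold items are fixed in advance. It is *static anonymous* if they are also the same for all buyers. Both of our theorems hold for every tie-breaking rule that does not look at future valuations.

### 2.3 Two Known Results

**Fact 2.3 ([2, Section 4]).** For all positive integers $k$ and $l$, there is a finite digraph in which every directed cycle has length at least $k$, and for every set $S$ of at most $l$ vertices, some vertex has an arc to every vertex of $S$. Loops count as cycles of length one.

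**Fact 2.4 ([11]).** Let $V_1,\dots,V_n$ be subadditive valuations. Let $S_1,\dots,S_n$ be random sets with $\sum_i\Pr[j\in S_i]\le1$ for every item $j$. Then there are disjoint sets $B_1,\dots,B_n$ with $\sum_iV_i(B_i)\ge\frac12\sum_i\mathbb E[V_i(S_i)]$.

## 3 Lower Bound for Dynamic Item Prices

**Theorem 3.1.** *For every integer $t\ge2$, there is an instance with $n$ i.i.d. subadditive buyers, where $\log\log\log n=O(t\log t)$, on which every dynamic item pricing has competitive ratio at least $t/10$. All but one of the valuations in the support are XOS.*

Adding buyers of value zero gives the bound of Table 1 for every large $n$.

### 3.1 Parameters and Items

The main parameters are
$$
K=4t,\qquad D=t!\,K^t,\qquad \delta_1=\frac1{32t^2},\qquad \delta_{d+1}=\delta_d^8,\qquad n=\delta_{D+1}^{-2},\qquad q_d=\frac{\delta_d^2}{n}.
$$
We call $d\in[D]$ a *level*. Since $n=(32t^2)^{2\cdot 8^D}$, we have $\log\log\log n=O(t\log t)$. The remaining parameters only control errors:
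$$
\eta=\frac{q_D^{\,n}}{n},\qquad \varepsilon=\frac{\eta}{3nD},\qquad B=\left\lceil\frac{tnD}{\varepsilon^2}\right\rceil,\qquad k_b=(2n)^b,
$$
$$
z=\left\lceil(4tnD/\varepsilon)^2\right\rceil,\qquad c=\lceil zD/\varepsilon\rceil,\qquad \gamma=\frac{\varepsilon z}{4c},\qquad R=\lceil 2tn/\gamma^2\rceil .
$$
We will use that $\sum_d\delta_d\le2\delta_1$, that $2\varepsilon\le\eta\le\min\{q_D,\delta_{D+1}\}$, and that $n\ge9D^2$.

**Coordinates.** Apply Fact 2.3 with $k=tn+1$ and $l=k_{B+1}$, and let $V$ be the vertex set. The set of *coordinates* is $N=V\times[R]$. We put an arc from $(u,r)$ to $(u',r')$ whenever there is an arc from $u$ to $u'$. A cycle on $N$ projects to a closed walk on $V$. Hence any set of at most $tn$ coordinates induces an acyclic digraph.

**Cells and items.** A *cell* is a point $x\in X=\{0,1,\dots,D\}^N$. Let $\mu$ be the product measure on $X$ under which each coordinate equals $d\in[D]$ with probability $q_d$, and equals $0$ otherwise. We write $\mathbb E_\mu$ for expectation over $x$, and $\mathbb E_C$ for conditional expectation given the coordinates in $C\subseteq N$.

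Each cell holds $c$ items, so $M=X\times[c]$. Item $j=(x,y)$ has *weight* $\omega_j=\mu(x)/c$, and its *unit price* under $p$ is $p_j/\omega_j$. Let $F_d^-(x)$ be the fraction of the items of cell $x$ with unit price below $1/\delta_d$. Let $F_d^+(x)$ be the fraction with unit price below $3/\delta_d$.

**Profiles.** A *profile* is a tuple $g=(g^1,\dots,g^D)$ of functions $X\to[0,1]$. We set $g^0=0$. For $J\subseteq N$, define the energy
$$
\mathcal E_g(J)=\sum_{d=1}^D\mathbb E_\mu\big[(\mathbb E_Jg^d)^2\big]\in[0,D].
$$
For $b\in[B+1]$, fix a set $J_b(g)$ of maximum energy among the sets of size at most $k_b$. Call $b\in[B]$ *stable* for $g$ if $\mathcal E_g(J_{b+1}(g))-\mathcal E_g(J_b(g))\le\varepsilon^2$. These increments are nonnegative and sum to at most $D$. So at most $D/\varepsilon^2$ values of $b$ are unstable.

If $b$ is stable, then Pythagoras' theorem and the Cauchy–Schwarz inequality give, for every level $d$,
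$$
\mathbb E_\mu\big|\mathbb E_Cg^d-\mathbb E_{J_b(g)}g^d\big|\le\varepsilon\qquad\text{whenever } C\supseteq J_b(g)\text{ and }|C|\le k_{b+1}. \tag{1}
$$
The set $J_1(g)\cup\dots\cup J_B(g)$ has at most $k_{B+1}$ elements. We can therefore fix $u(g)\in V$ such that, for every $r$, the coordinate $(u(g),r)$ has an arc to each element of this set.

### 3.2 The Small Buyers

A small buyer is rewarded for reporting the prices of a random sample of items. Her report selects a coordinate, and she then wants the cells in which that coordinate is nonzero. A private random index makes all coordinates open to her almost equally attractive, so she has almost no reason to misreport.

Formally, she draws uniformly random disjoint sets $Q_1,\dots,Q_D\subseteq[c]$, each of size $z$, and an independent uniform $r\in[R]$. An item $j=(x,y)$ with $y\in Q_d$ is a *probe* of level $d$, with threshold $\theta_j=2\omega_j/\delta_d$. A *report* is a set $I$ of probes. It determines
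$$
g_I^d(x)=\frac{|\{y\in Q_d:(x,y)\in I\}|}{z},\qquad f_I=(u(g_I),r),\qquad \beta_I=\sum_{\text{probes }j\notin I}\theta_j .
$$
It also determines an additive function $\alpha_I$, given on $j=(x,y)$ by
$$
\alpha_I(j)=\begin{cases}2\theta_j&\text{if } j\in I,\\ 3\omega_j/\delta_d&\text{if $j$ is not a probe and } x_{f_I}=d\ge1,\\ 0&\text{otherwise.}\end{cases}
$$
Her valuation is $w(\varnothing)=0$ and $w(S)=\max_I\,(\beta_I+\alpha_I(S))$ for $S\ne\varnothing$. It is XOS, because it is the maximum over $I$ and $j$ of the additive functions $\alpha_I(S)+\beta_I\mathbf 1\{j\in S\}$.

The probes have total weight $zD/c\le\varepsilon$. Hence
$$
w(M)\le\frac{4\varepsilon}{\delta_D}+\sum_d\frac{3q_d}{\delta_d}\le\frac{8\delta_1}{n}=\frac1{4t^2n}. \tag{2}
$$

**Lemma 3.2.** *Fix a price vector $p$. With probability at least $1-1/(tn)$ over a small buyer's valuation, the following holds for whichever utility-maximizing set she buys. There are a profile $g$ and a coordinate $f$ such that:*

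1. *$\mathbb E_\mu(F_d^--g^d)^+\le\varepsilon$ and $\mathbb E_\mu(g^d-F_d^+)^+\le\varepsilon$ for every level $d$;*
2. *$f$ has an arc to every element of $J_1(g)\cup\dots\cup J_B(g)$;*
3. *in every cell $x$ with $x_f=d\ge1$, she buys at least an $F_d^+(x)-\varepsilon$ fraction of the items.*

The proof is in Appendix A.1.

### 3.3 The Large Buyer

We first abstract the features of a run in which all buyers are small. In the following definition, $h_s^d(x)$ stands for the fraction of cell $x$ on offer in round $s$ at unit price $O(1/\delta_d)$. The second condition expresses that stock is limited.

**Definition 3.3 (Record).** A *record* is a sequence of coordinates and profiles $(f_s,h_s)_{s\in[n]}$ such that:

- **(R1)** $h_s$ depends only on coordinates to which $f_s$ has an arc;
- **(R2)** $\mu\{x:\sum_{s}h_s^{x_{f_s}}(x)\ge2\}\le\eta$.

Let $Y_s^d=\{x:h_s^d(x)\ge1/(2t)\}$. Round $s$ *hits* $x$ at level $d$ if $x\in Y_s^d$ and $x_{f_s}=d$. By (R2),
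$$
\mu\{x: x\text{ is hit by at least $K$ rounds}\}\le\eta. \tag{3}
$$
Write $s'\prec s$ if there is a directed path of positive length from $f_s$ to $f_{s'}$ inside $\{f_1,\dots,f_n\}$. This set induces an acyclic digraph, so $\prec$ is a strict partial order on the rounds. It need not agree with the arrival order.

**Definition 3.4 (Typical round).** Round $\tau$ of a record is *typical* if there are disjoint, possibly empty, sets of rounds $W^1,\dots,W^D$, called *windows*, such that:

- their union is a chain of $\prec$;
- for $d<d'$, every round of $W^d$ precedes every round of $W^{d'}$;
- for every level $d$,
$$
\mu\big\{x\in Y_\tau^d:\ x\in Y_s^d\text{ for fewer than }\delta_d^4n\text{ rounds }s\in W^d\big\}\le\delta_d/2. \tag{4}
$$

Thus, nearly everything offered in a typical round is put at risk in many other rounds. The next two lemmas are the core of the proof. The first says that most rounds are typical. The second says that the accumulated risk leaves some cells missing from any $t$ typical offers at once.

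**Lemma 3.5.** *Every record has at most $n/t$ rounds that are not typical.*

**Lemma 3.6.** *Take any $t$ records, and a typical round $\tau_i$ of record $i$ for each $i\in[t]$. Write $Y^d_{i,s}$ for the sets of record $i$. Then there are levels $d_1,\dots,d_t$ such that*
$$
\mu\Big(X\setminus\bigcup_{i=1}^tY_{i,\tau_i}^{d_i}\Big)\ge7t\max_i\delta_{d_i}.
$$

They are proved in Appendices A.2 and A.3. For $A\subseteq M$, let $\rho_A(x)$ be the fraction of the items of cell $x$ that belong to $A$.

**Definition 3.7 (Light set).** For $b\in[B]$, a set $A\subseteq M$ is *$b$-light* if there are a record, a typical round $\tau$ of it, and a set $J\subseteq N$ with $|J|\le k_b$, such that
$$
\mathbb E_\mu\big(\mathbb E_C\rho_A-h_\tau^d\big)^+\le2\delta_d\qquad\text{for all } d\in[D]\text{ and all } C\supseteq J\text{ with }|C|\le k_{b+1}.
$$

Let $\mathrm{cov}_b(S)$ be the least number of $b$-light sets whose union contains $S$, or $\infty$ if there is no such cover. The valuation of a large buyer is
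$$
v(S)=\frac1B\sum_{b=1}^Bv_b(S),\qquad\text{where } v_b(S)=\min\{1,\ \mathrm{cov}_b(S)/t\}.
$$
Covering numbers are monotone and subadditive. Truncation and averaging preserve both properties, so $v$ is a subadditive valuation.

**Lemma 3.8.** $v(M)=1$.

*Proof.* Suppose $b$-light sets $A_1,\dots,A_t$ cover $M$, with repetitions allowed. For each $i$, take the record, the round $\tau_i$ and the set $J$ that witness lightness. Let $C$ be the union of these $t$ sets $J$, so $|C|\le tk_b\le k_{b+1}$. Take $d_1,\dots,d_t$ from Lemma 3.6.

Since the sets cover $M$, we have $\sum_i\mathbb E_C\rho_{A_i}\ge1$ everywhere. Outside $\bigcup_iY_{i,\tau_i}^{d_i}$ we also have $\sum_ih_{i,\tau_i}^{d_i}<1/2$, and therefore
$$
\sum_i\big(\mathbb E_C\rho_{A_i}-h_{i,\tau_i}^{d_i}\big)^+\ge1/2 .
$$
By Markov's inequality and lightness, this holds on a set of measure at most $4\sum_i\delta_{d_i}\le4t\max_i\delta_{d_i}$. This contradicts Lemma 3.6. ∎

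### 3.4 Proof of Theorem 3.1

**Construction.** Independently, each of the $n$ buyers is large with probability $1/(nt)$. Otherwise she draws a small valuation as in Section 3.2.

**Prophet value.** The expected number of large buyers is $1/t$, and the expected number of pairs of them is at most $1/(2t^2)$. By Lemma 3.8,
$$
\mathbb E[\mathrm{OPT}]\ge\Pr[\text{some buyer is large}]\ge\frac1t-\frac1{2t^2}\ge\frac1{2t}.
$$

**Dynamic item prices.** Fix a dynamic item pricing. A large buyer never pays more than $1$. So at prices $p$ her value is at most $\mathrm{val}(p)=\max\{v(A):p(A)\le1\}$. Run the pricing on $n$ independent small buyers, and let $p_1,\dots,p_n$ be the posted vectors. We claim that
$$
\frac1n\sum_{\tau=1}^n\mathbb E[\mathrm{val}(p_\tau)]\le\frac4t. \tag{5}
$$

The vector $p_s$ is independent of buyer $s$'s valuation. So with probability at least $1-1/t$, the conclusion of Lemma 3.2 holds in every round. Fix such a run, and write $g_s$, $f_s$ and $F^\pm_{s,d}$ for the objects of round $s$.

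At most $nD/\varepsilon^2\le B/t$ values of $b$ are unstable for some $g_s$. Fix any other $b$, and put $h_s=\mathbb E_{J_b(g_s)}g_s$.

*Step 1: $(f_s,h_s)_s$ is a record.* Condition (R1) follows from part 2 of Lemma 3.2. Each item is sold at most once, so part 3 gives $\sum_sF^+_{s,x_{f_s}}(x)\le1+n\varepsilon$ for every cell $x$, where $F^+_{s,0}=0$. Together with part 1, this yields
$$
\mathbb E_\mu\Big(\sum_sg_s^{x_{f_s}}-1\Big)^+\le n\varepsilon+nD\varepsilon .
$$
Let $C=\bigcup_s(J_b(g_s)\cup\{f_s\})$. It has size at most $n(k_b+1)\le k_{b+1}$. Since $C$ contains every $f_s$, Jensen's inequality shows that the last bound still holds when each $g_s^d$ is replaced by $\mathbb E_Cg_s^d$. By (1), replacing these in turn by $h_s^d$ costs at most $nD\varepsilon$. Hence
$$
\mathbb E_\mu\Big(\sum_sh_s^{x_{f_s}}-1\Big)^+\le3nD\varepsilon=\eta,
$$
which implies (R2).

*Step 2: if $\tau$ is typical and $p_\tau(A)\le1$, then $A$ is $b$-light.* The items of $A$ with unit price at least $1/\delta_d$ have total weight at most $\delta_d$. Hence $\mathbb E_\mu(\rho_A-F^-_{\tau,d})^+\le\delta_d$. Part 1 of Lemma 3.2 then gives $\mathbb E_\mu(\rho_A-g_\tau^d)^+\le\delta_d+\varepsilon$. For any $C\supseteq J_b(g_\tau)$ with $|C|\le k_{b+1}$, Jensen's inequality and (1) give
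$$
\mathbb E_\mu\big(\mathbb E_C\rho_A-h_\tau^d\big)^+\le\delta_d+2\varepsilon\le2\delta_d .
$$

Thus $v_b(A)\le1/t$ for every $A$ with $p_\tau(A)\le1$, except in three cases:

- the run violates the conclusion of Lemma 3.2;
- $b$ is unstable for some round;
- neither of these occurs, but $\tau$ is not typical.

For a random run and uniform $b$ and $\tau$, each case has probability at most $1/t$, the last by Lemma 3.5. Since $v_b\le1$, this proves (5).

**Total welfare.** We return to the actual instance.

- By (2), the small buyers contribute at most $1/(4t^2)$.
- Buyer $\tau$ is the first large buyer with probability at most $1/(nt)$. Conditioned on this event, her prices have the distribution of $p_\tau$ above. By (5), the first large buyer contributes at most $4/t^2$ in expectation.
- The remaining large buyers contribute at most the number of pairs of large buyers, whose expectation is at most $1/(2t^2)$.

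Therefore $\mathbb E[\mathrm{ALG}]\le5/t^2$, and the competitive ratio is at least $t/10$. ∎

**Remark 3.9.** On this instance, offering only the whole set $M$ at price $1/2$ is constant-competitive. So a single fixed bundle price can outperform every dynamic item pricing by an unbounded factor in welfare.

## 4 An Upper Bound Independent of the Number of Items

**Theorem 4.1.** *For $n$ independent subadditive buyers, there is a non-adaptive item pricing with competitive ratio $O(\log\log n)$.*

As in [10], we consider static prices whose sale probabilities are squared repeatedly. We stop once these probabilities fall below $1/n$, because we can then afford to reserve a separate set for each buyer.

*Proof.* Let $\mathrm{ALG}^*$ be the supremum of the expected welfare of non-adaptive pricings. Let $(O_1,\dots,O_n)$ be an optimal allocation for $(v_1,\dots,v_n)$. Fix $\xi>0$.

**Prescribing the sale probabilities.** Fix $q\in(0,1)$, and let $L$ exceed every possible value. For $p\in[0,L]^M$, post the static prices $P$ obtained by adding independent uniform noise from $[0,\xi]$ to each entry of $p$. Almost surely there are no ties.

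The probability $\sigma_j(p)$ that item $j$ is sold is continuous in $p$, because it averages a bounded measurable function over a box that moves with $p$. Map each $p_j$ to the point of $[0,L]$ nearest to $p_j+\sigma_j(p)-q$. By Brouwer's theorem [5], this map has a fixed point.

At a fixed point $p_j<L$, since an item of price at least $L$ is never sold. Hence $\sigma_j(p)\le q$, with equality if $p_j>0$. The expected revenue is therefore at least $q\sum_jp_j$.

**One scale.** Run these prices on an independent copy of the valuations, and let $T$ be the set of sold items. Let $G$ be a random set, independent of everything else, with $\Pr[j\in G]\le2q$ for every $j$.

The set available to buyer $i$ in this run contains $M\setminus T$. This available set and the prices are jointly independent of her own valuation. We may therefore compute her expected utility using $v_i$, and it is at least
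$$
\mathbb E\big[v_i((O_i\cap G)\setminus T)-P(O_i\cap G)\big].
$$
The sets $O_i$ are disjoint, so the price terms sum to at most $2q\sum_jp_j+m\xi$ in expectation. Since welfare is utility plus revenue,
$$
\sum_i\mathbb E\big[v_i((O_i\cap G)\setminus T)\big]\le2\,\mathrm{ALG}^*+m\xi. \tag{6}
$$

**Combining the scales.** Let $k=\lceil\log_2(1+\log_2n)\rceil$. For $a\in[k]$, draw $T_a$ independently as above with $q=2^{-2^{a-1}}$. Put $G_0=M$ and $G_a=G_{a-1}\cap T_a$. Then $\Pr[j\in G_a]\le2^{1-2^a}$, so (6) applies to each pair $(G_{a-1},T_a)$. By subadditivity,
$$
\mathbb E[\mathrm{OPT}]\le k\,(2\,\mathrm{ALG}^*+m\xi)+\sum_i\mathbb E[v_i(G_k)].
$$

The set $G_k$ is independent of the valuations, and it contains each item with probability at most $1/n$. Apply Fact 2.4 with $V_i(S)=\mathbb E[v_i(S)]$ and $S_i=G_k$. Offering buyer $i$ the items of $B_i$ at price $0$, and all others at price $\infty$, gives expected welfare $\sum_iV_i(B_i)$. Hence $\sum_i\mathbb E[v_i(G_k)]\le2\,\mathrm{ALG}^*$.

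Letting $\xi\to0$ gives $\mathbb E[\mathrm{OPT}]\le(2k+2)\,\mathrm{ALG}^*$. ∎

## 5 Conclusion and Open Problems

No item pricing, however adaptive, achieves a constant ratio for subadditive buyers, even when they are identically distributed. Two quantitative questions remain.

1. What is the optimal ratio as a function of $n$? Our bounds are nearly triple-logarithmic from below and double-logarithmic from above.
2. What is the optimal ratio of dynamic prices as a function of $m$? Our instance has an enormous number of items, and we have not shown that it matches the $O(\log\log\log m)$ guarantee of static prices.

## A Deferred Proofs from Section 3

### A.1 Small buyers report accurately

*Proof of Lemma 3.2.* Define the score of a report by
$$
\Phi(I)=\beta_I+\sum_j(\alpha_I(j)-p_j)^+ .
$$
Let $I^\circ$ be the truthful report, which consists of the probes with $p_j<\theta_j$.

**Choosing the report.** We claim that some report $I$ has $\Phi(I)\ge\Phi(I^\circ)$ and is such that the buyer takes every item with $p_j<\alpha_I(j)$.

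If no item has $p_j<\alpha_{I^\circ}(j)$, take $I=I^\circ$. Otherwise, buying exactly those items gives utility at least $\Phi(I^\circ)>0$, so the purchased set $S$ is nonempty. Let $I$ attain the maximum in $w(S)$. Then $\Phi(I)\ge w(S)-p(S)\ge\Phi(I^\circ)$. Every item with $p_j<\alpha_I(j)$ lies in $S$, since adding it would otherwise raise her utility. This proves the claim.

Put $g=g_I$ and $f=f_I$. Part 2 of the lemma holds by the choice of $u(g)$. Part 3 holds because at most an $\varepsilon$ fraction of each cell consists of probes. It remains to prove part 1.

**The coordinates are almost equally attractive.** Fix $Q_1,\dots,Q_D$. The items that are not probes contribute $\Gamma(f_I)$ to $\Phi(I)$, where for $e\in N$,
$$
\Gamma(e)=\sum_d\mathbb E_\mu\big[\varphi_d\,\mathbf 1\{x_e=d\}\big],\qquad \varphi_d(x)=\frac1c\sum_{y\notin Q_1\cup\dots\cup Q_D}\Big(\frac3{\delta_d}-\frac{p_{(x,y)}}{\omega_{(x,y)}}\Big)^+ .
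$$
Let $\bar\Gamma=\sum_dq_d\,\mathbb E_\mu\varphi_d$. For fixed $d$, the functions $\mathbf 1\{x_e=d\}-q_d$ for $e\in N$ are orthogonal and have squared norm at most $q_d$. Bessel's inequality gives
$$
\sum_{e\in N}\Big(\mathbb E_\mu\big[\varphi_d\,(\mathbf 1\{x_e=d\}-q_d)\big]\Big)^2\le q_d\,\mathbb E_\mu\varphi_d^2\le\frac9n .
$$
By Cauchy–Schwarz, $\sum_e(\Gamma(e)-\bar\Gamma)^2\le9D^2/n\le1$. So at most $\gamma^{-2}$ coordinates have $|\Gamma(e)-\bar\Gamma|>\gamma$.

These coordinates do not depend on $r$. With probability at least $1-\gamma^{-2}/R\ge1-1/(2tn)$, none of them lies in $V\times\{r\}$. In that case $\Gamma(f_I)-\Gamma(f_{I^\circ})\le2\gamma$.

**Few probes are misreported.** A probe contributes $(2\theta_j-p_j)^+$ to the score if it is reported, and $\theta_j$ otherwise. The report $I^\circ$ maximizes each of these contributions.

Call a probe *wrong* if $j\in I$ and $p_j\ge3\theta_j/2$, or if $j\notin I$ and $p_j<\theta_j/2$. A wrong probe loses at least $\theta_j/2\ge\omega_j$ relative to $I^\circ$. Since $\Phi(I)\ge\Phi(I^\circ)$, the wrong probes have total weight at most $2\gamma$.

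Let $\psi_d(x)$ be the fraction of the level-$d$ probes of cell $x$ that are wrong. Then $\mathbb E_\mu\psi_d\le2\gamma c/z=\varepsilon/2$.

**The probes are representative.** Define $\hat F_d^\pm(x)$ like $F_d^\pm(x)$, but as fractions of the level-$d$ probes of cell $x$. By the definition of a wrong probe,
$$
\hat F_d^--\psi_d\le g^d\le\hat F_d^++\psi_d .
$$
The set $Q_d$ is a uniform $z$-subset of $[c]$. So for each $x$, the variable $\hat F_d^\pm(x)$ has mean $F_d^\pm(x)$ and variance at most $1/(4z)$. By Markov's inequality, $\mathbb E_\mu|\hat F_d^\pm-F_d^\pm|$ exceeds $\varepsilon/2$ with probability at most $1/(\varepsilon\sqrt z)$.

A union bound over the $2D$ choices of level and sign gives failure probability at most $1/(2tn)$. Adding the failure probability for $r$, part 1 holds with probability at least $1-1/(tn)$. ∎

### A.2 Most rounds are typical

*Proof of Lemma 3.5.*

**Antichains offer little.** We first show that every antichain $\Lambda$ of $\prec$ and every level $d$ satisfy
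$$
\sum_{s\in\Lambda}\mu(Y_s^d)\le K. \tag{7}
$$
Let $E$ be the set of cells that lie in $Y_s^d$ for at least $K$ rounds $s\in\Lambda$. There are no arcs among the coordinates $f_s$ with $s\in\Lambda$. So by (R1), $E$ does not depend on any of them.

With probability at least $q_D^{\,n}$, independently of $E$, all these coordinates equal $d$. When both events occur, the cell is hit by at least $K$ rounds. By (3), $\mu(E)\le\eta/q_D^{\,n}=1/n$. The sum in (7) is thus at most $(K-1)+n\mu(E)\le K$.

**Defining the windows.** Partition the rounds into chains by repeatedly removing a longest chain. Put $\ell_d=\delta_d^2n$ for $d\le D+1$, and $\nu_d=\delta_d^4n$ for $d\le D$. These are integers, and $\ell_{d+1}\le\nu_d$.

For a round $\tau$, let $W^d_\tau$ consist of the rounds of its chain that lie more than $\ell_{d+1}$ and at most $\ell_d$ places below $\tau$. These windows are disjoint and ordered as Definition 3.4 requires. Let $U_\tau^d$ be the set whose measure appears in (4). We fix $d$ and bound $\sum_\tau\mu(U_\tau^d)$.

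**Long chains.** Cut the chains of length at least $\ell_d$ into intervals of at most $\ell_d$ rounds, using at most $2n/\ell_d$ intervals in total.

Fix a cell $x$ and an interval, and consider the rounds $s$ of the interval with $x\in Y_s^d$. If $2\nu_d$ of them lie below a round $\tau$ of the interval, then at least $2\nu_d-\ell_{d+1}\ge\nu_d$ of them lie in $W_\tau^d$. So $x\in U_\tau^d$ for at most $2\nu_d$ rounds $\tau$ of the interval.

The long chains therefore contribute at most $4n\nu_d/\ell_d=4\delta_d^2n$.

**Short chains.** When the first chain shorter than $\ell_d$ is about to be removed, the remaining rounds contain no chain of length $\ell_d$. By Mirsky's theorem [18], they can be partitioned into fewer than $\ell_d$ antichains: group them by the length of the longest remaining chain that ends at them. Since $U_\tau^d\subseteq Y_\tau^d$, inequality (7) shows that they contribute at most $K\ell_d=K\delta_d^2n$.

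In total, $\sum_\tau\mu(U_\tau^d)\le2K\delta_d^2n$. Hence (4) fails at level $d$ for at most $4K\delta_dn$ rounds. Summing over $d$, at most $8K\delta_1n=n/t$ rounds are not typical. ∎

### A.3 Small risks accumulate

*Proof of Lemma 3.6.* Write $f_{i,s}$ for the coordinates of record $i$, and $W_i^d$ for the windows of $\tau_i$. We construct a shrinking set $Z$ of cells. Whenever a record offers a noticeable part of $Z$ in its typical round, we pass to the cells that this record hits once more. Limited stock ends this process for each record.

**Ordering the records.** There are at most $tn$ coordinates $f_{i,s}$, so they induce an acyclic digraph. Give the distinct ones *positions* $1,2,\dots$ so that every arc among them leads to a smaller position. Give all other coordinates position $0$.

By (R1), the set $Y_{i,s}^d$ depends only on positions smaller than that of $f_{i,s}$. Positions also increase strictly along every chain of every record.

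Let $e_i(d)$ be the largest position of a coordinate $f_{i,s}$ with $s\in W_i^1\cup\dots\cup W_i^d$, or $0$ if there is none. For each level $d$, choose a permutation that sorts $e_1(d),\dots,e_t(d)$. Since $D=t!\,K^t$, some $K^t$ levels $\lambda_1<\dots<\lambda_{K^t}$ share the same permutation.

Relabel the records so that $e_1(\lambda_a)\le\dots\le e_t(\lambda_a)$ for every $a$. Then
$$
\text{for } i'\le i,\ a<a'\text{ and } s\in W_i^{\lambda_{a'}},\text{ the position of } f_{i,s}\text{ exceeds } e_i(\lambda_a)\ge e_{i'}(\lambda_a). \tag{8}
$$

**The process.** Start with $Z=X$ and $a=0$. Treat the records in the order $i=1,\dots,t$. For record $i$, put $\Delta_i=K^{t-i}$ and repeat the following.

1. Let $d=\lambda_{a+\Delta_i}$.
2. If $\mu(Z\cap Y_{i,\tau_i}^d)<\delta_d$, set $d_i=d$ and move to the next record.
3. Otherwise make a *step*: replace $Z$ by the set $Z'$ of cells in $Z$ that some round of $W_i^d$ hits at level $d$, and replace $a$ by $a+\Delta_i$.

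Before the first step, $Z$ depends on no coordinate. By (8) and induction, after a step of record $i$ the set $Z$ depends only on positions at most $e_i(\lambda_a)$. Moreover, every coordinate of the window used in the next step has a larger position.

**The measure after a step.** Consider a step of record $i$ at level $d$, and list $W_i^d$ as $s_1\prec s_2\prec\cdots$. Let $E_k$ be the set of cells in $Z\cap Y_{i,s_k}^d$ that none of $s_1,\dots,s_{k-1}$ hits at level $d$.

The set $E_k$ depends only on positions smaller than that of $f_{i,s_k}$. Splitting $Z'$ according to the first hit therefore gives
$$
\mu(Z')=q_d\sum_k\mu(E_k).
$$
By (4) and the test in item 2, the cells of $Z$ that lie in at least $\delta_d^4n$ of the sets $Y_{i,s_k}^d$ have measure at least $\delta_d/2$. Each such cell outside $Z'$ lies in at least $\delta_d^4n$ of the sets $E_k$. Since $q_d\,\delta_d^4n=\delta_d^6$, we obtain $\mu(Z')\ge\delta_d^6\,(\delta_d/2-\mu(Z'))$. Using $\delta_d\le1/(32t)$,
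$$
\mu(Z')\ge\delta_d^7/4\ge8t\,\delta_{d+1}. \tag{9}
$$

**Each record makes fewer than $K$ steps.** Different steps of one record use disjoint windows. After $K$ steps, every cell of $Z$ would be hit by $K$ rounds of that record. But (9) gives $\mu(Z)\ge8t\delta_{D+1}>\eta$, which contradicts (3).

It follows by induction that record $i$ starts with $a\le K^t-K\Delta_i$ and performs at most $K$ tests. So every index $a+\Delta_i$ that the process uses is at most $K^t$, and all of $d_1,\dots,d_t$ are defined.

**The final set.** After record $i$ finishes, the later records increase $a$ by at most
$$
(K-1)(\Delta_{i+1}+\dots+\Delta_t)=\Delta_i-1 .
$$
So the last step of the whole process has level smaller than $d_i$, for every $i$. By (9), the final set $Z$ satisfies $\mu(Z)\ge8t\max_i\delta_{d_i}$. This also holds if no step is made, since then $\mu(Z)=1$.

Since $Z$ only shrinks, $\mu(Z\cap Y_{i,\tau_i}^{d_i})<\delta_{d_i}$ for every $i$. Removing these $t$ intersections from $Z$ leaves measure at least $7t\max_i\delta_{d_i}$. ∎
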